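\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\bG}{\mathbf G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ent}{\mathrm{Ent}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
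\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[A product theorem for arbitrary moduli]{A product theorem for Chevalley groups modulo arbitrary ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a simply connected simple Chevalley group, and let $R$ be a finite quotient of the ring of integers of a global field whose characteristic is zero or large in terms of $\bG$. We prove that a subset of $\bG(R)$ that is not concentrated on cosets of subgroups of large index boundedly generates a congruence subgroup of small level. In particular, it grows under tripling unless it is already very large. Nothing is assumed about the factorization of the modulus. We deduce that a probability measure on $\bG(R)$ has power Fourier decay if and only if the mass it gives to cosets decays like a power of the index.
\end{abstract}
\maketitle

\section{Introduction}

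Helfgott's product theorem \cite{Hel08} says that a generating set $A$ of $\SL_2(\F_p)$ satisfies $|AAA|\geq |A|^{1+\delta}$ unless it is already close in size to the whole group. Breuillard, Green and Tao \cite{BGT11} and Pyber and Szab\'o \cite{PS16} extended it to all finite simple groups of Lie type of bounded rank. Through the argument of Bourgain and Gamburd \cite{BG08}, these theorems turn the escape of a random walk from subgroups into a spectral gap.

Over a ring with zero divisors, generation is no longer the right hypothesis. If $A$ consists of two generators of $\SL_2(\Z/p^{2m}\Z)$ and the kernel of reduction modulo $p^m$, then $|AAA|\leq 27|A|$. This set is concentrated on a subgroup of large index, which suggests the following.

\begin{question}\label{question}
For an arbitrary ideal $\fa$ of a ring of integers $\cO$, is concentration on cosets of subgroups the only obstruction to growth, and to a spectral gap, in $\bG(\cO/\fa)$?
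\end{question}

For square-free moduli, product theorems were proved by Bourgain, Gamburd and Sarnak \cite{BGS10}, Varj\'u \cite{Var12}, and Salehi Golsefidy and Varj\'u \cite{SGV12}. Powers of a fixed prime were treated by Bourgain and Gamburd \cite{BG09}, and certain square-free moduli in positive characteristic by Longo and Salehi Golsefidy \cite{LSG22}. Expansion modulo all integers was obtained by Bourgain and Varj\'u \cite{BV12} and by He and de Saxc\'e \cite{HdS22} without a product theorem. They use random walks on tori, and their generators are fixed integer matrices.

Tang and Zhang \cite{TZa} proved a bounded generation conjecture of Salehi Golsefidy \cite{SG20} for the ring $\cO/\fa$, and applied it to super approximation \cite{TZb}. Building on this, Zhang \cite{Zha26} recently obtained a product theorem for $\SL_2(\Z/q\Z)$ with $q$ arbitrary, assuming non-concentration on linear congruences. He needed it for generating sets that vary with $q$, which arise in the study of Zaremba's conjecture.

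We answer Question \ref{question} in every rank, for number fields and function fields together. Fix a simply connected simple Chevalley group scheme $\bG$ of dimension $N$, for example $\SL_n$. Let $e=e(\bG)$ be the positive multiple of $6$ chosen in the Appendix. For $D\geq 2$, let $\cR(D)$ be the class of finite commutative principal ideal rings $R$ such that
\begin{equation}\label{class}
|R/eR|\leq D,\qquad \#\{\text{maximal ideals }\fp: |R/\fp|\leq x\}\leq x^D\quad (x\geq 2).
\end{equation}
This class is closed under quotients. It contains $\cO/\fa$ for all nonzero ideals in all number fields of degree at most $d$, with $D=D(d,\bG)$. It contains $\F_p[t]/(f)$ for all $p\nmid e$ and $f\neq0$. More generally, with $D=r+1$, it contains every finite principal ideal ring that is a quotient of $\Z[1/e][x_1,\dots,x_r]$. So for monogenic rings of integers and ideals prime to $e$, our constants do not depend on the degree. Throughout, all constants may depend on $\bG$ and $D$.

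Write $G=\bG(R)$, and let $G(\fa)$ be the kernel of reduction modulo $\fa$. A set $A$ is \emph{symmetric} if $1\in A=A^{-1}$. A probability measure $\mu$ on $G$ is \emph{$(\kappa,K)$-spread} if
\begin{equation}\label{spread}
\mu(gH)\leq K[G:H]^{-\kappa}\quad\text{for all subgroups $H\leq G$ and all $g\in G$}.
\end{equation}
For $K=|R|^\epsilon$ this puts no condition on subgroups of small index. Our main result is the following.

\begin{theorem}\label{main}
Given $0<\kappa,\eta<1$, there are $\epsilon,\delta>0$ and $C\in\Z_+$ such that the following hold for every $R\in\cR(D)$.
\begin{enumerate}
\item[(i)] If a symmetric set $A\subset G$ contains the support of a $(\kappa,|R|^\epsilon)$-spread measure, then $A^C\supset G(\fa)$ for an ideal $\fa$ with $|R/\fa|\leq |R|^\eta$.
\item[(ii)] If the uniform measure on a set $A\subset G$ is $(\kappa,|R|^\epsilon)$-spread and $|A|\leq |G|^{1-\eta}$, then $|AAA|\geq |G|^\delta|A|$.
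\end{enumerate}
\end{theorem}

From it we obtain a noncommutative counterpart of the character sum estimates of \cite{Bou08} and \cite{TZa}, together with its converse. For a unitary representation $\rho$, put $\rho(\mu)=\sum_g\mu(g)\rho(g)$, and let $\|\cdot\|$ be the operator norm.

\begin{theorem}\label{decay}
Let $R\in \cR(D)$, let $\mu$ be a probability measure on $G$, and let $K\geq1$.
\begin{enumerate}
\item[(i)] For each $0<\kappa<1$ there is $\tau=\tau(\kappa)>0$ such that, if $\mu$ is $(\kappa,K)$-spread, then
\[
\|\rho(\mu)\|\ll_\kappa K(\dim\rho)^{-\tau}\quad\text{for every irreducible }\rho.
\]
\item[(ii)] For each $\tau>0$ there is $\kappa=\kappa(\tau)>0$ such that, if $\|\rho(\mu)\|\leq K(\dim\rho)^{-\tau}$ for every irreducible $\rho$, then $\mu$ is $(\kappa,O(K))$-spread.
\end{enumerate}
\end{theorem}

Since the constants are uniform, the same equivalence holds on the profinite group $\bG(\widehat\cO)$, with open subgroups in \eqref{spread}. We also get an expansion criterion in which the generators may vary freely with the modulus.

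\begin{corollary}\label{expander}
For each $0<\kappa<1$ there is $c>0$ with the following property. Let $R\in\cR(D)$ and let $\mu$ be a symmetric probability measure on $G$. Suppose that $\mu^{*2l}(H)\leq[G:H]^{-\kappa}$ for every subgroup $H$ and every $l\geq\kappa^{-1}\log[G:H]$. Then $\|\rho(\mu)\|\leq 1-c$ for every nontrivial irreducible $\rho$.
\end{corollary}

Thus expansion modulo arbitrary ideals is reduced to escape from subgroups. We do not prove that every generating set escapes at a uniform rate. That is open even modulo primes; see \cite{BB26}.

We now outline the proof and indicate where its ideas come from. For a local ring, we prove a sum-product theorem in a matrix algebra, uniformly in the ring (compare \cite{He19} over the reals). The proof uses ratio sets, as in \cite{BKT04} and \cite{GKZ21}. At a suitably small scale, the ratios form an exact subring. This subring contains the image of the whole group generated by $A$, so no classification of subrings or subgroups is needed. As in \cite{BG09}, traces supply scalars, and commutators carry the result back to the group.

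For a general ring, an entropy version of the selection procedure of \cite{Bou08} and \cite{TZa} shows that a bounded power of $A$ is large on a positive proportion of the local factors. We then attach the remaining factors in boundedly many steps. If a step failed, we would have an approximate homomorphism from the factors already treated to the new ones. Approximate homomorphisms play a similar role in \cite{TZb} and \cite{SGS}. Here true homomorphisms cannot be ruled out, since many factors may be isomorphic. Instead, we observe that their graphs are subgroups on which $\mu$ would concentrate.

\subsection*{Notation}
Write $R=\prod_{i\in I}R_i$, where $R_i$ is local, with maximal ideal $\fp_i$, residue field of size $Q_i$, and $|R_i|=Q_i^{m_i}$. For $S\subset I$ put $R_S=\prod_{i\in S}R_i$, $G_S=\bG(R_S)$ and $W_S=\log|R_S|$, the \emph{weight} of $S$. Put $W=W_I$. The projection to $G_S$ is written $\pi_S$ or $g\mapsto g_S$. For a local ring we drop the index, and $v$ denotes the valuation, with $v(0)=m$. We have
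\[
|R/\fa|\leq[G:G(\fa)]\leq|R/\fa|^N.
\]
By \eqref{class}, factors of bounded size have bounded total weight, $|I|=o(W)$ as $W\to\infty$, and for some integer $s_0=s_0(D)$,
\begin{equation}\label{zeta}
\sum_{\fc}|R/\fc|^{-s_0}\leq\prod_i(1-Q_i^{-s_0})^{-1}<2,
\end{equation}
where $\fc$ runs over all ideals of $R$. Condition \eqref{spread} is preserved by the inversion $\mu\mapsto\tilde\mu$, by convolution with any probability measure, and by passage to a quotient group.

Two reductions for Theorem \ref{main} will be used throughout. First, we may assume that $|R|$ is large. Indeed, if $|R|$ is bounded, we can take $|R|^\epsilon<2^\kappa$, so that $A$ lies in no coset of a proper subgroup. Then $A$ generates $G$, and $|AA|>|A|$ unless $A=G$. Second, for any class of rings, (i) implies (ii), by the inequality
\[
|(A\cup A^{-1}\cup\{1\})^C|\leq(3|AAA|/|A|)^{O(C)}|A|,
\]
which follows from Ruzsa's triangle inequality (see \cite{Tao08}).

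\section{Sum-product and the Local Case}

In this section $R$ is local, and we prove the following.

\begin{theorem}\label{local}
Theorem \ref{main} holds for the local rings in $\cR(D)$.
\end{theorem}

\subsection{A sum-product theorem for matrices}
Let $M=\mathrm{Mat}_N(R)$. For $B\subset M$, put $B_1=B\cup\{0,1\}$ and
\[
B_{k+1}=(B_k+B_k)\cup(B_k-B_k)\cup B_kB_k .
\]
We write $|Y|_j$ for the number of classes modulo $\fp^j$ that meet a set $Y$.

\begin{proposition}\label{sumproduct}
Given $0<\kappa,\eta<1$, there are $\epsilon>0$ and $C$ such that the following holds when $m\geq C$. Suppose that the ring generated by $B\subset M$ contains $\fp^{\lfloor\epsilon m\rfloor}M$, and that $B$ contains a set $T$ of scalars with
\[
|T|_j\geq Q^{\kappa j}\qquad(\epsilon m\leq j\leq m).
\]
Then $B_C\supset\fp^{\lfloor\eta m\rfloor}M$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\epsilon\to0$ and $C,m\to\infty$. Passing to a subsequence, we may assume that for every $k$ the functions $x\mapsto m^{-1}\log_Q|B_k|_{\lfloor xm\rfloor}$ converge uniformly on $[0,1]$ to an $N^2$-Lipschitz function $f_k$. Let $F=\sup_kf_k$.

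\smallskip
\emph{Step 1: $F$ is nearly linear near $0$.}
If $\epsilon m\leq j\leq m$, the pigeonhole principle gives
\begin{equation}\label{scalar}
t\in T-T\quad\text{with}\quad \lfloor\kappa j/2\rfloor\leq v(t)<j.
\end{equation}
Taking powers, we see that for any fixed $\sigma>0$, the valuations of the scalars in some fixed $B_k$ are $\sigma m$-dense in $[0,m]$. Also, if $t$ is a scalar, $tY\subset B_k$ and $j+v(t)\leq m$, then
\begin{equation}\label{fibre}
|B_{k+1}|_{j+v(t)}\geq|B_k|_{v(t)}\,|Y|_j .
\end{equation}
These two facts give $F(x+y)\geq F(x)+F(y)$. Hence $F(x)/x$ tends to its infimum $\alpha$ as $x\to0$.

Put $r=\lceil2(N^2+2)/\kappa\rceil$. Fix $0<x<\eta/(r+6)$ so small that
\begin{equation}\label{linear}
|F(y)-\alpha y|\leq\kappa x/10\qquad(0\leq y\leq6x).
\end{equation}
Fix $k\geq3$ with $f_k(4x)\geq F(4x)-\kappa x/10$, and put $n=\lfloor xm\rfloor$.

\smallskip
\emph{Step 2: the ratios form a ring.}
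Let
\[
\Omega=\{\xi\in M:\ t\xi\in B_k-B_k\text{ for some }t\in T-T\text{ with }v(t)<n\}.
\]
Then $B_1\subset\Omega$. We claim that, far enough along the sequence, $\Omega+\fp^{3n}M$ is a subring.

If not, then infinitely often there are $\xi_1,\xi_2\in\Omega$, with denominators $t_1,t_2$, such that $\xi=\xi_1-\xi_2$ or $\xi=\xi_1\xi_2$ lies outside $\Omega+\fp^{3n}M$. Let $T_0\subset T$ be a set of representatives of $T$ modulo $\fp^n$. A congruence
\[
b+\xi t\equiv b'+\xi t'\pmod{\fp^{4n}},\qquad b,b'\in B_k,\quad t,t'\in T_0,\quad t\neq t',
\]
would put $\xi$ in $\Omega+\fp^{3n}M$. So $Y=B_k+\xi T_0$ satisfies $|Y|_{4n}\geq Q^{\kappa n}|B_k|_{4n}$. On the other hand, $t_1t_2Y\subset B_{k'}$ for every $k'\geq k+10$. Along a subsequence, $v(t_1t_2)/m$ tends to some $y\leq2x$. Applying \eqref{fibre} to $B_{k'}$ and letting $k'\to\infty$, we get
\[
F(4x+y)\geq F(y)+F(4x)+\tfrac9{10}\kappa x,
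\]
contrary to \eqref{linear}. This proves the claim. With $s=\lfloor\epsilon m\rfloor$, which is eventually less than $n$, it follows that
\begin{equation}\label{allratios}
\fp^sM\subset\Omega+\fp^{3n}M.
\end{equation}

\smallskip
\emph{Step 3: filling an ideal.}
Choose $0\leq u\leq n$ and the intersection $T'$ of $T_0$ with a class modulo $\fp^u$ so as to maximize $Q^{\kappa u/2}|T'|$. Comparing with $u=0$ gives $\kappa n\leq\kappa u/2+n-u$, so $w:=n-u\geq\kappa n/2$. For independent uniform $t,t'\in T'$, maximality gives
\[
\mathbb P\big(v(t-t')\geq u+i\big)\leq Q^{-\kappa i/2}\qquad(0\leq i\leq w).
\]

Let $V=\fp^{s+u}M/\fp^{s+n}M$. For a nontrivial character $\chi$ of $V$, let $i\geq1$ be least such that $\chi$ is trivial on $\fp^{s+u+i}M$. At most $Q^{N^2i}$ characters have a given $i$. For $\xi\in\fp^sM$, the number $\E_{t,t'}\chi(\xi(t-t'))$ is nonnegative, and its average over $\xi$ is $\mathbb P(v(t-t')\geq u+i)$. By averaging, there are $\xi_1,\dots,\xi_r\in\fp^sM$ with
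\[
\sum_{\chi\neq1}\prod_{l=1}^r\E_{t,t'}\chi(\xi_l(t-t'))\leq\sum_{i\geq1}Q^{N^2i-r\kappa i/2}<1.
\]
Fourier inversion shows that $\sum_l\xi_l(T'-T')$ maps onto $V$.

By \eqref{allratios} we may take every $\xi_l$ in $\Omega$. Multiply by the product of their denominators. We find that some fixed $B_{k''}$ contains representatives of all of $\fp^aM/\fp^{a+w}M$, where $a\leq(r+2)n\leq\eta m$. Take $t$ as in \eqref{scalar} with $j=w$. Then
\[
\fp^aM\subset\sum_{0\leq i\leq m/v(t)}t^iB_{k''}.
\]
The ratio $m/v(t)$ is bounded along the sequence, which is a contradiction.
\end{proof}

\subsection{Bounded length}
We use the product theorem over fields in the following standard form.

\begin{thmx}[\cite{BGT11}, \cite{PS16}]\label{field}
Let $Q\geq5$ and $\kappa>0$. If $A$ is a symmetric generating set of $\bG(\F_Q)$ with $|A|\geq Q^\kappa$, then $A^C=\bG(\F_Q)$ for some $C=C(\kappa,\bG)$.
\end{thmx}

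If $Q>D$, then $e$ is a unit of $R$, and in particular $Q\geq5$.

\begin{lemma}\label{bounded}
Let $m\leq L$ and $Q>D$. If a symmetric set $A$ generates $G$ and $|A|_1\geq Q^\kappa$, then $A^C=G$ for some $C=C(\kappa,L)$.
\end{lemma}

\begin{proof}
Modulo $\fp$ this is Theorem \ref{field}. Suppose that $A^k$ maps onto $G/G(\fp^j)$, where $1\leq j<m$. Then $A^{2k+1}$ meets $G(\fp^j)\setminus G(\fp^{j+1})$. Indeed, otherwise $A^{k+1}$ and $A^k$ have the same image modulo $\fp^{j+1}$. That image is then the whole group, and $A^k$ itself meets $G(\fp^j)\setminus G(\fp^{j+1})$.

By Lemma \ref{span}(a) with $a=0$, products of $O(1)$ conjugates of such an element and its inverse fill $G(\fp^j)/G(\fp^{j+1})$. The conjugating elements can be taken in $A^k$. Now use induction on $j$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $A$ be as in Theorem \ref{main}(i). By \eqref{spread},
\begin{equation}\label{twofacts}
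[G:\langle A\rangle]\leq Q^{\epsilon m/\kappa},\qquad|A|_j\geq Q^{\kappa j-\epsilon m}\quad(0\leq j\leq m).
\end{equation}
Suppose first that $m>L$, where $L$ is large in terms of $\kappa$ and $\eta$. Let $\fg$ be the Lie algebra of $\bG$, identify $M$ with $\End(\fg\otimes R)$, and put $\cA=\Ad(A)$. By Lemma \ref{span}(b), the ring generated by $\cA$ contains $\fp^\Delta M$ with $\Delta=O(\epsilon m/\kappa+1)$.

Any set generating an $R$-submodule of $M$ has a generating subset with at most $N^2$ elements. Moreover, the words in $N^2$ generic $N\times N$ matrices span a finitely generated module over the polynomial ring, over $\Z$, in their entries, since that ring is noetherian. So for some $k_0=k_0(N)$, the $R$-algebra generated by $\cA$ is spanned by $\cA^{k_0}$. Choose $y_1,\dots,y_{N^2}\in\cA^{k_0}$ whose $R$-span contains $\fp^\Delta M$. We may assume that $v(\tr y_1)\leq\Delta$.

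The traces $\tr(xy_i)$ modulo $\fp^j$ determine $x\in M$ modulo $\fp^{j-\Delta}$, and the kernel of $\Ad$ has bounded size over every quotient of $R$. Hence
\[
T=\{\tr(x)\tr(y_1):x\in\cA^{k_0+1}\}
\]
satisfies $|T|_j^{N^2}\gg|A|_{j-2\Delta}$. By \eqref{twofacts}, if $\epsilon$ is small and $L$ is large, Proposition \ref{sumproduct} applies to $B=\cA\cup T$ with parameters $\kappa/(2N^2)$ and $\eta'=\kappa\eta/(1000N)$. It gives $B_{C_1}\supset\fp^aM$ with $a=\lfloor\eta'm\rfloor$.

We next eliminate the scalars, using the Capelli polynomial
\[
c(X;Z)=\sum_{\sigma\in S_{N^2}}\mathrm{sgn}(\sigma)\,Z_0X_{\sigma(1)}Z_1\cdots X_{\sigma(N^2)}Z_{N^2}.
\]
It is alternating and multilinear in $X_1,\dots,X_{N^2}$, and $M$ is free of rank $N^2$. The operator $X\mapsto xXy$ has trace $\tr(x)\tr(y)$. This gives Razmyslov's identity
\begin{equation}\label{capelli}
\tr(x)\tr(y)\,c(X;Z)=\sum_ic(X_1,\dots,xX_iy,\dots,X_{N^2};Z).
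\end{equation}
If the $X_i$ are the distinct matrix units, one can choose matrix units $Z_i$ so that only the term $\sigma=1$ survives, and $c$ is then a matrix unit. By multilinearity, some value $c_0$ of $c$ with all arguments in $\cA^{k_0}$ has an entry of valuation at most $(2N^2+1)\Delta$.

Each element of $B_{C_1}$ is a bounded signed sum of terms of the form (product of elements of $T$)$\cdot$(word in $\cA$). Repeated use of \eqref{capelli} gives $\fp^aMc_0\subset\cA_{C_2}$. The sum $\sum_i\fp^aMc_0y_i$ contains $\fp^{a+\Delta}$ times the two-sided ideal generated by $c_0$. Thus
\begin{equation}\label{ringgen}
\cA_{C_3}\supset\fp^{a+(2N^2+2)\Delta}M\supset\fp^{\lfloor2\eta'm\rfloor}M.
\end{equation}

Put $j'=\lfloor\eta m/60\rfloor$ and $j=\lfloor\kappa j'/(2N)\rfloor$. By \eqref{twofacts}, $|A|_{j'}>Q^{Nj}$. So there is $h\in A^2$ in $G(\fp^u)\setminus G(\fp^{u+1})$ for some $j\leq u<j'$. In $G(\fp^u)/G(\fp^{2u})\cong\fg\otimes\fp^u/\fp^{2u}$, products of conjugates of $h^{\pm1}$ correspond to signed sums of adjoint translates. Since $2\eta'm\leq u/2$, \eqref{ringgen} shows that a bounded power of $A$ covers the levels $[\lceil3u/2\rceil,2u)$, in the sense defined before Lemma \ref{extend}. That lemma gives $A^C\supset G(\fp^{60u})$, and $60u\leq\eta m$.

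Finally, let $m\leq L$. We may assume that $Q$ is large. For small $\epsilon$, \eqref{twofacts} and Lemma \ref{dimension} show that $A$ generates $G$ and that $|A|_1\geq Q^{\kappa/2}$. Lemma \ref{bounded} completes the proof. \qed

\section{Two Propositions Towards the Proof of Theorem \ref{main}}

The first proposition is the flattening argument of Bourgain and Gamburd. We apply it first to local rings, and at the end to all of $\cR(D)$. It rests on a form of the Balog--Szemer\'edi--Gowers theorem. Here $\|\cdot\|_2$ is taken with respect to counting measure.

\begin{thmx}[{\cite[Lemma 15]{Var12}}, after \cite{BG08}]\label{bsg}
Let $\nu$ be a symmetric probability measure on a finite group, and suppose that $\|\nu*\nu\|_2>\|\nu\|_2/K$ with $K>2$. Then there is a set $B$ with
\[
|B|\leq K^{O(1)}\|\nu\|_2^{-2},\quad|BBB|\leq K^{O(1)}|B|,\quad\min_{g\in B}\nu*\nu(g)\geq K^{-O(1)}/|B|,
\]
where the implied constants are absolute.
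\end{thmx}

\begin{proposition}\label{flatten}
Suppose that Theorem \ref{main}(ii) holds for a subclass of $\cR(D)$. Given $0<\kappa,\eta<1$, there are $\epsilon>0$ and $r\in\Z_+$ such that, for every sufficiently large $R$ in the subclass and all $(\kappa,|R|^\epsilon)$-spread measures $\nu_1,\dots,\nu_r$,
\[
\|\nu_1*\cdots*\nu_r\|_2^2\leq|R|^\eta/|G|.
\]
\end{proposition}

\begin{proof}
Let $\nu$ be symmetric and $(\kappa,|R|^\epsilon)$-spread, with $\|\nu\|_2^2>|R|^\eta/|G|$. Suppose that $\|\nu*\nu\|_2>|R|^{-\epsilon}\|\nu\|_2$. The set $B$ of Theorem \ref{bsg} then has size at most $|R|^{O(\epsilon)-\eta}|G|$ and tripling at most $|R|^{O(\epsilon)}$, and its uniform measure is $(\kappa,|R|^{O(\epsilon)})$-spread. For small $\epsilon$ this contradicts Theorem \ref{main}(ii).

So $\|\nu*\nu\|_2\leq|R|^{-\epsilon}\|\nu\|_2$. Iterating, we find a power $r\geq2$ of $2$, depending only on $\kappa$ and $\eta$, with
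\[
\|(\tilde\nu_l*\nu_l)^{*r/2}\|_2^2\leq|R|^\eta/|G|\qquad(1\leq l\leq r).
\]
The left side is the $2r$-th power of the Schatten $2r$-norm of convolution by $\nu_l$ on $\ell^2(G)$, for the normalized trace. H\"older's inequality for Schatten norms gives the result.
\end{proof}

The second proposition treats very large sets. Its additive part follows the appendix of \cite{TZa}.

\begin{proposition}\label{large}
There is a constant $C$ such that, for every $\eta>0$ and every $R\in\cR(D)$ that is large in terms of $\eta$, the following holds. If $B\subset G$ is symmetric and $|B|\geq|R|^{-\eta}|G|$, then $B^C\supset G(\fa)$ for an ideal $\fa$ with $|R/\fa|\leq|R|^{24N\eta}$.
\end{proposition}

\begin{proof}
The set $B^2$ has density at least $|R|^{-\eta}$ in every subgroup of $G$. Fix a root $\alpha$, with root subgroup $u_\alpha$ and coroot $h_\alpha$. By \eqref{squares}, both
\[
X=\{x:u_\alpha(x)\in B^2\}\quad\text{and}\quad Y=\{y^2:h_\alpha(y)\in B^2\}
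\]
have at least $|R|^{1-2\eta}$ elements.

Choose a coset $x_0+bR$ maximizing $|X\cap(x_0+bR)|\,|R/bR|^{2/3}$. Comparison with $b=1$ gives $|R/bR|\leq|R|^{6\eta}$. Write a uniform element of this intersection as $x_0+bx$. By maximality, for any ideal $\fc\supset\Ann(b)$, the variable $x$ lies in a given class modulo $\fc$ with probability at most $|R/\fc|^{-2/3}$. Define $b'$ and an independent variable $y$ from $Y$ in the same way.

Let $\chi$ be an additive character of $R$ that is trivial on $\Ann(bb')$, and let $\fc$ be its conductor, that is, the largest ideal in its kernel. The pairing $\chi(xy)$ is perfect on $R/\fc$. By Cauchy--Schwarz and Parseval,
\[
|\E\chi(xy)|\leq|R/\fc|^{1/2-1/3-1/3}=|R/\fc|^{-1/6}.
\]
At most $|R/\fc|$ characters have conductor $\fc$. By \eqref{zeta} and Fourier inversion, a sum of $6(s_0+1)$ independent copies of $xy$ takes every value modulo $\Ann(bb')$. So a bounded sum of copies of $(X-X)(Y-Y)$ contains $bb'R$, an ideal of index at most $|R|^{12\eta}$.

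Since $h_\alpha(y)u_\alpha(x)h_\alpha(y)^{-1}=u_\alpha(y^2x)$, a bounded power of $B$ contains $u_\alpha(bb'R)$. Let $\fb$ be the intersection of these ideals over all roots, and apply Lemma \ref{roots}, taking $\fa=\fb^2$.
\end{proof}

\section{Amplification}

We now pass from one local factor to a positive proportion of them. We write $\Ent$ for Shannon entropy.

\begin{proposition}\label{portion}
Given $0<\kappa,\eta<1$, there are $c,\epsilon>0$ and $C$ such that the following holds for all sufficiently large $R\in\cR(D)$. If a symmetric set $A$ contains the support of a $(\kappa,|R|^\epsilon)$-spread measure $\mu$, then there are $S\subset I$ and integers $0\leq a_i\leq\eta m_i$ with
\[
W_S\geq cW,\qquad\pi_S(A^C)\supset\prod_{i\in S}G_i(\fp_i^{a_i}).
\]
\end{proposition}

\begin{proof}
Put $\eta_0=\eta/(96N)$. By Theorem \ref{local}, Proposition \ref{flatten} applies to local rings. Let $\epsilon_0$ and $r$ be its constants for the parameters $\kappa/2$ and $\eta_0$. Discard the factors $R_i$ that are too small for it, or that have $|R_i|^{\epsilon_0/2}<2$. Their total weight is bounded.

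Let $\nu$ be a probability measure on one of the remaining $G_i$. As long as possible, choose a coset $gH$ with $[G_i:H]\geq|R_i|^{\epsilon_0/2}$ whose part not yet removed has mass greater than $[G_i:H]^{-\kappa/2}$, and remove that part. This gives disjoint pieces $E_1,E_2,\dots$ and a remainder $E_0$. Let $\beta(\nu)=1-\nu(E_0)$.

If $\beta(\nu)\leq1/2$, the normalized restriction of $\nu$ to $E_0$ is $(\kappa/2,|R_i|^{\epsilon_0})$-spread. Entropy is concave, and $\Ent(\nu)\geq-\log\|\nu\|_2^2$. Hence for arbitrary probability measures $\nu_1,\dots,\nu_r$ on $G_i$,
\begin{equation}\label{localentropy}
\Ent(\nu_1*\cdots*\nu_r)\geq\log|G_i|-\Big(\eta_0+2N\sum_l\beta(\nu_l)\Big)\log|R_i|.
\end{equation}
If some $\beta(\nu_l)$ exceeds $1/2$, this is trivial because the right side is negative.

Let $X$ have law $\mu$, and put $\theta=\eta_0/(2Nr)$. For $i\notin S$, let $\nu_{i,S}$ be the conditional law of $X_i$ given $X_S$. We claim that, for small $c$ and $\epsilon$, if $W_S<cW$ then some remaining $i\notin S$ satisfies
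\begin{equation}\label{good}
\E\,\beta(\nu_{i,S})\leq\theta.
\end{equation}

Suppose not. For each such $i$, let $Z_i$ be the label of the piece containing $X_i$ in the decomposition attached to $\nu_{i,S}$. Let $H_i$ be the subgroup used to define this piece, with $H_i=G_i$ when $Z_i=0$. These indices have total weight at least $W/2$, so
\[
\Lambda:=\sum_i\E\log[G_i:H_i]\geq\theta\epsilon_0W/4.
\]
The lower bound on the masses of the pieces gives
\[
\Ent(Z_i\mid X_S)\leq\tfrac\kappa2\,\E\log[G_i:H_i]+1.
\]
On the other hand, each value of $(X_S,(Z_i)_i)$ confines $X$ to a coset of a subgroup of index $\prod_i[G_i:H_i]$. By \eqref{spread},
\[
\kappa\Lambda-\epsilon W\leq\Ent(X_S,(Z_i)_i)\leq NcW+\tfrac\kappa2\Lambda+|I|.
\]
Since $|I|=o(W)$, this is impossible when $c$ and $\epsilon$ are small and $W$ is large. The claim follows.

Starting from the empty set, add indices satisfying \eqref{good} one at a time until $W_S\geq cW$. Let $Y$ be the product of $r$ independent copies of $X$. Expand $\Ent(Y_S)$ by the chain rule, in the order in which the indices were chosen. In each term, condition further on the earlier coordinates of all $r$ copies, which can only decrease the entropy. Then \eqref{localentropy} and \eqref{good} give
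\[
\log|\pi_S(A^r)|\geq\Ent(Y_S)\geq\log|G_S|-2\eta_0W_S.
\]
By Proposition \ref{large}, $\pi_S(A^C)$ contains $\prod_iG_i(\fp_i^{a_i})$ with $\sum_ia_i\log Q_i\leq\eta W_S/2$. The indices with $a_i\leq\eta m_i$ carry at least half the weight of $S$. We keep only those, and halve $c$.
\end{proof}

\section{Gluing}

We need the following stability theorem for homomorphisms.

\begin{thmx}[\cite{BCLR08}]\label{blr}
Let $f:\Gamma\to\Gamma'$ be a map of finite groups. If $f(xy)\neq f(x)f(y)$ for a proportion at most $\delta<1/6$ of the pairs $(x,y)$, then there is a homomorphism $\Gamma\to\Gamma'$ that differs from $f$ on a proportion at most $2\delta$ of $\Gamma$.
\end{thmx}

\begin{lemma}\label{kernel}
Let $A$ be a symmetric set containing the support of a $(\kappa,K)$-spread measure $\mu$. Let $S,T\subset I$ be disjoint, and suppose that $\pi_S(A)$ contains a subgroup $\Gamma$ of $G_S$. Fix integers $1\leq b_i\leq m_i$ for $i\in T$, and put $\omega(U)=\sum_{i\in U}b_i\log Q_i$ for $U\subset T$. If
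\begin{equation}\label{gluecond}
\kappa\,\omega(T)/4>\log[G_S:\Gamma]+\log K+|T|,
\end{equation}
then there is $h\in A^3$ with $h_S=1$ and
\[
\omega\big(\{i\in T:\Ad h_i\not\equiv1\bmod\fp_i^{b_i}\}\big)\geq\omega(T)/100.
\]
\end{lemma}

\begin{proof}
Suppose not, and put $\theta=1/100$. Write $\bar g_i$ for $\Ad g_i$ modulo $\fp_i^{b_i}$. These elements form a group $\bar G_i$ of order at least $Q_i^{b_i}$, since $\Ad$ is injective on root subgroups. Choose $\psi:\Gamma\to A$ with $\psi(x)_S=x$, and let $\psi_i(x)\in\bar G_i$ be the image of $\psi(x)$.

Every defect $\psi(x)\psi(y)\psi(xy)^{-1}$ lies in $A^3$ and is trivial on $S$. So its image in $\bar G_i$ is nontrivial only for a set of indices of $\omega$-weight at most $\theta\omega(T)$. By averaging, there is $T'\subset T$ with $\omega(T')\geq\omega(T)/2$ such that each $\psi_i$ with $i\in T'$ satisfies the hypothesis of Theorem \ref{blr} with $\delta=2\theta$. Let $\varphi_i:\Gamma\to\bar G_i$ be the resulting homomorphisms, and put
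\[
d(x)=\omega(\{i\in T':\psi_i(x)\neq\varphi_i(x)\}).
\]
Then $\E_xd(x)\leq4\theta\omega(T)$, and $d(x)\leq d(xy^{-1})+d(y)+\theta\omega(T)$ for all $x,y$. Averaging over $y$ gives $d(x)\leq9\theta\omega(T)$ for \emph{every} $x\in\Gamma$.

Let $g\in A^2$ with $g_S\in\Gamma$. Then $g\psi(g_S)^{-1}$ lies in $A^3$ and is trivial on $S$. So $g$ belongs to
\[
H_U=\{g\in G:\ g_S\in\Gamma,\ \bar g_i=\varphi_i(g_S)\text{ for all }i\in U\}
\]
for some $U\subset T'$ with $\omega(U)\geq(\frac12-10\theta)\omega(T)\geq\omega(T)/4$. Each such $H_U$ is a subgroup of index at least $\exp(\omega(T)/4)$. The measure $\tilde\mu*\mu$ is $(\kappa,K)$-spread and is supported in $A^2$. Using Cauchy--Schwarz for the first inequality, we obtain
\[
[G_S:\Gamma]^{-1}\leq\tilde\mu*\mu(\{g:g_S\in\Gamma\})\leq2^{|T|}K\exp(-\kappa\omega(T)/4).
\]
This contradicts \eqref{gluecond}.
\end{proof}

The next proposition attaches new factors. It is essential that $c$ does not depend on $\zeta$.

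\begin{proposition}\label{glue}
Given $0<\kappa,\eta<1$ and $L\geq1$, there is $c>0$ with the following property. For every $0<\zeta<1$ there are $\zeta',\epsilon>0$ and $L',C$ such that the following holds for all sufficiently large $R\in\cR(D)$.

Let $A$ be a symmetric set containing the support of a $(\kappa,|R|^\epsilon)$-spread measure. Suppose that $\pi_S(A)\supset G_S(\fa)$ with $|R_S/\fa|\leq|R|^{\zeta'}$. Let $J\subset I\setminus S$ have $W_J\geq\eta W$, and suppose that either
\begin{enumerate}
\item[(a)] $m_i\leq L$ and $Q_i>D$ for all $i\in J$, or
\item[(b)] $m_i>L'$ for all $i\in J$.
\end{enumerate}
Then there are $T\subset J$ and an ideal $\fb$ of $R_T$ with
\[
W_T\geq cW,\qquad|R_T/\fb|\leq|R|^\zeta,\qquad\pi_{S\cup T}(A^C)\supset G_S(\fa)\times G_T(\fb).
\]
\end{proposition}

\begin{proof}
It suffices to cover $G_T(\fb)$ by elements of a bounded power of $A$ that are trivial on $S$.

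\smallskip
\emph{Case (a).}
Apply Proposition \ref{portion} to $R_J$, with $1/(2L)$ in place of $\eta$. All the $a_i$ are then zero. So we get $T_1\subset J$ with $W_{T_1}\gg_{\kappa,\eta,L}W$ and $\pi_{T_1}(A^{C_1})=G_{T_1}$.

If $\zeta'$ and $\epsilon$ are small, Lemma \ref{kernel} applies to $T_1$, with $b_i=1$ and $\Gamma=G_S(\fa)$. It gives $h\in A^3$ with $h_S=1$, and $T\subset T_1$ with $W_T\geq W_{T_1}/(100L)$, such that $h_i$ is noncentral modulo $\fp_i$ for all $i\in T$. The symmetric set
\[
E=\{ghg^{-1}\cdot g'h^{-1}g'^{-1}:g,g'\in A^{C_1}\}
\]
is trivial on $S$, and $\pi_T(E)$ is a product $\prod_{i\in T}E_i$ of conjugation-invariant sets.

The group $\bG(\F_{Q_i})$ is quasisimple, so the normal subgroup $\langle E_i\rangle$ maps onto it. Hence $G_i/\langle E_i\rangle$ has prime power order. By Lemma \ref{dimension}, $G_i$ is perfect, so $E_i$ generates $G_i$. The set $E_i$ contains a translate of the conjugacy class of $h_i$, so the same lemma gives $|E_i|_1\geq(Q_i-1)/2\geq Q_i^{1/3}$. Lemma \ref{bounded} now yields $\pi_T(E^{C_2})=G_T$, and we take $\fb=R_T$.

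\smallskip
\emph{Case (b).}
Put $n_i=\lfloor\zeta m_i/120\rfloor$. For large $L'$ we have $n_i\geq\zeta m_i/240$. Let $\ell$ be the constant of Lemma \ref{span}. Apply Proposition \ref{portion} to the quotient ring $\prod_{i\in J}R_i/\fp_i^{2n_i}$, with $1/(8\ell)$ in place of $\eta$. This requires $\epsilon$ to be small in terms of $\zeta$, but the proportion obtained does not depend on $\zeta$. We get $T_1\subset J$ with $W_{T_1}\gg_{\kappa,\eta}W$ such that $\pi_{T_1}(A^{C_1})$ covers the levels $[a_i,2n_i)$, where $a_i\leq n_i/(4\ell)$.

If $\zeta'$ and $\epsilon$ are small in terms of $\kappa,\eta,\zeta$, Lemma \ref{kernel} applies to $T_1$ with $b_i=n_i$. It gives $h\in A^3$ with $h_S=1$, and $T\subset T_1$ with $W_T\geq W_{T_1}/200$, such that $\Ad h_i\not\equiv1$ modulo $\fp_i^{n_i}$ for all $i\in T$.

For $i\in T$, choose $Y_i\in\fg\otimes\fp_i^{n_i}/\fp_i^{2n_i}$ with $(\Ad h_i-1)Y_i\neq0$. Choose $g\in A^{C_1}$ representing all the $Y_i$. Then $h'=hgh^{-1}g^{-1}$ is trivial on $S$, and
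\[
h'_i\in G_i(\fp_i^{u_i})\setminus G_i(\fp_i^{u_i+1}),\qquad n_i\leq u_i<2n_i\qquad(i\in T).
\]
Conjugation on $G_i(\fp_i^{u_i})/G_i(\fp_i^{2u_i})$ depends on the conjugating element only modulo $\fp_i^{u_i}$. So, using $A^{C_1}$, we can conjugate by arbitrary elements of $G_i(\fp_i^{a_i})$, independently for each $i\in T$. For large $L'$ we have $\ell(a_i+v_i(e))\leq u_i/2$. By Lemma \ref{span}(a), products of boundedly many conjugates of $h'^{\pm1}$ cover the levels $[\lceil3u_i/2\rceil,2u_i)$ on $T$. These products are trivial on $S$.

Since $m_i\leq240u_i/\zeta$, Lemma \ref{extend} applies for large $L'$. It gives the conclusion with $\fb=\prod_{i\in T}\fp_i^{60u_i}$, and $60u_i\leq\zeta m_i$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{main}]
We prove (i) for large $R$. For each $L$, let $c$ be given by Proposition \ref{glue}, and put $r=\lceil1/c\rceil$. Starting from $\zeta_r=\eta/r$, choose $\zeta_r\geq\zeta_{r-1}\geq\dots\geq\zeta_1>0$ with $r\zeta_{j-1}\leq\zeta'(\zeta_j)$. Let $\Phi(L)$ exceed $L$ and all the numbers $L'(\zeta_j)$.

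Put $L_1=1$ and $L_{s+1}=\Phi(L_s)$. For some $s\leq\lceil1/\eta\rceil$, the indices with $L_s<m_i\leq L_{s+1}$ have weight at most $\eta W$. Fix $L=L_s$. There are boundedly many choices of $s$, so all constants below can be taken independent of it.

Discard these indices. Discard also those with $m_i\leq L$ and $Q_i\leq D$, which have bounded weight. Every remaining index is of type (a) or (b) in Proposition \ref{glue}.

Start with $S=\emptyset$. As long as the remaining indices outside $S$ have weight at least $2\eta W$, those of one type form a set $J$ with $W_J\geq\eta W$. At the $j$-th step, apply Proposition \ref{glue} with $\zeta=\zeta_j$, and replace $S$ by $S\cup T$ and $A$ by $A^C$. This is allowed because the ideal produced by the earlier steps has index at most
\[
|R|^{\zeta_1+\dots+\zeta_{j-1}}\leq|R|^{\zeta'(\zeta_j)}.
\]
The process stops after at most $r$ steps. At that point $W_S\geq(1-4\eta)W$, and the projection of a bounded power $A^{C}$ of the original set contains $G_S(\fa)$ with $|R_S/\fa|\leq|R|^\eta$. Hence $|A^C|\geq|R|^{-5N\eta}|G|$. Proposition \ref{large} gives (i) with $120N^2\eta$ in place of $\eta$. As $\eta$ is arbitrary, the theorem follows.
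\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
(i) By Lemma \ref{dimension} we may replace $R$ by a quotient with $|R|\ll(\dim\rho)^{4N}$. By Theorem \ref{main}, Proposition \ref{flatten} now holds for all of $\cR(D)$. Let $\epsilon$ and $r$ be its constants for $\eta=1/(10N)$, and put $\tau=\min\{\epsilon/N,1/(8r)\}$.

The bound is trivial if $\dim\rho$ is bounded or if $K\geq(\dim\rho)^\tau$. Otherwise $R$ is large and $K\leq|G|^\tau\leq|R|^\epsilon$. Plancherel's formula gives
\[
\dim\rho\cdot\|\rho(\mu)\|^{4r}\leq|G|\,\|(\tilde\mu*\mu)^{*r}\|_2^2\leq|R|^\eta\leq(\dim\rho)^{1/2},
\]
as required.

(ii) Let $x\geq1$. By Lemma \ref{dimension} and \eqref{zeta}, $\sum_{\dim\rho\leq x}(\dim\rho)^2\ll x^{C}$ for a constant $C$. Let $P$ be the projection of $\ell^2(G/H)$ onto its constituents of dimension at most $x$. It has rank $O(x^C)$ and commutes with $G$, so $\|P\delta_{gH}\|_2^2\ll x^C/[G:H]$ for every $g$. Therefore
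\[
\mu(gH)=\langle\mu*\delta_H,\delta_{gH}\rangle\ll x^C/[G:H]+Kx^{-\tau}.
\]
Take $x=[G:H]^{1/(2C)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{expander}]
The hypothesis passes to quotients, so we may again assume that $|R|\ll(\dim\rho)^{4N}$. Put $l=\lceil\kappa^{-1}\log|G|\rceil$. Since $\mu^{*l}(gH)^2\leq\mu^{*2l}(H)$, the measure $\nu=\mu^{*l}$ is $(\kappa/2,1)$-spread. Theorem \ref{decay} gives $\|\rho(\mu)\|^l\ll(\dim\rho)^{-\tau}$, which suffices when $\dim\rho$ is large.

Otherwise $|G|$ and $l$ are bounded. If $\|\rho(\nu)\|=1$, then $\nu$ is supported on a coset of the stabilizer of a nonzero vector, which is impossible for a $(\kappa/2,1)$-spread measure. Compactness gives a uniform gap.
\end{proof}

\appendix
\section{Some Elementary Lemmas}

For background on Chevalley groups, see \cite{Ste}. Let $\fg$ be the Lie algebra of $\bG$ over $\Z$, and let $E_\alpha$ be the tangent vector of the root subgroup $u_\alpha$. By Burnside's theorem, the products of two or more operators $\ad E_\alpha$ span $\End(\fg\otimes\mathbb Q)$. So we can fix positive integers $\ell$ and $e$, depending only on $\bG$, such that
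\begin{itemize}
\item $e$ is divisible by $6$ and by the order of the centre of $\bG$;
\item $e\fg\subset[\fg,\fg]$;
\item $e\End(\fg)$ lies in the $\Z$-span of the products $\ad E_{\alpha_1}\cdots\ad E_{\alpha_l}$ with $2\leq l<\ell$.
\end{itemize}

Let $R\in\cR(D)$ be local. For $1\leq w\leq u$, there is an isomorphism
\[
G(\fp^u)/G(\fp^{u+w})\cong\fg\otimes\fp^u/\fp^{u+w}.
\]
It takes conjugation to $\Ad$. Commutators map $G(\fp^u)\times G(\fp^{u'})$ into $G(\fp^{u+u'})$, and for $w\leq\min\{u,u'\}$ they induce the Lie bracket on these quotients. We have $v(e)\leq\log_2D$. The kernel of $\Ad$ is the group of $R$-points of the centre, and it has $O(1)$ elements by Hensel's lemma and \eqref{class}.

In a local ring, $y^2=1$ has at most $2|R/2R|$ solutions. So for any $R\in\cR(D)$,
\begin{equation}\label{squares}
\#\{y^2:y\in R^*\}\geq4^{-|I|}D^{-1}|R|=|R|^{1-o(1)}.
\end{equation}

\begin{lemma}\label{span}
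Let $R$ be local, let $M=\End(\fg\otimes R)$, and let $a\geq0$ be an integer.
\begin{enumerate}
\item[(a)] Every element of $\fp^{\ell(a+v(e))}M$ is a sum of $O(1)$ differences $\Ad g-\Ad g'$ with $g,g'\in G(\fp^a)$.
\item[(b)] If $H\leq G$ has index at most $Q^a$, then the additive span of $\Ad H$ contains $\fp^{\ell(a+v(e))}M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\Ad u_\alpha(x)$ is a polynomial in $x$ of degree at most $3$, with linear term $x\ad E_\alpha$. Hence
\[
6x\ad E_\alpha=-11+18\Ad u_\alpha(x)-9\Ad u_\alpha(2x)+2\Ad u_\alpha(3x),
\]
and the coefficients on the right sum to zero. Multiplying $l$ such identities expresses $6^lx_1\cdots x_l\ad E_{\alpha_1}\cdots\ad E_{\alpha_l}$ as a bounded sum of differences. When each $x_j$ ranges over $\fp^a$, their product ranges over $\fp^{la}$. This proves (a).

For (b) we may assume that $a<m$. Each $X_\alpha=\{x:u_\alpha(x)\in H\}$ is an additive subgroup of index at most $Q^a$, so it contains an element of valuation at most $a$. Suppose that an additive character of conductor $\fp^j$ is trivial on $X_\alpha X_{\alpha'}$. Then the images of $X_\alpha$ and $X_{\alpha'}$ are orthogonal for a perfect pairing on $R/\fp^j$. So $Q^{2j-2a}\leq Q^j$, and $j\leq2a$. Thus the additive span of $X_\alpha X_{\alpha'}$ contains $\fp^{2a}$, and that of $X_{\alpha_1}\cdots X_{\alpha_l}$ contains $\fp^{la}$ for $l\geq2$. We conclude as in (a).
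\end{proof}

For $R=\prod_iR_i$, we say that $B\subset G$ \emph{covers the levels} $[a_i,b_i)$ if every element of $\prod_iG_i(\fp_i^{a_i})$ is congruent modulo $\prod_i\fp_i^{b_i}$ to an element of $B$. If $B$ covers $[a_i,b_i)$ and $B'$ covers $[b_i,c_i)$, then $BB'$ covers $[a_i,c_i)$.

\begin{lemma}\label{extend}
For each $K$ there is $C$ with the following property. Let $R\in\cR(D)$, and let $u_i\geq C$ be integers with $m_i\leq Ku_i$. If a symmetric set $B$ covers the levels $[\lceil3u_i/2\rceil,2u_i)$, then $B^C\supset\prod_iG_i(\fp_i^{60u_i})$.
\end{lemma}

\begin{proof}
We may assume that $K\geq60$. Put $w_i=\lfloor u_i/5\rfloor$, and let $32\leq k\leq K$. Any integer $d_i\in[1.6ku_i,1.7ku_i]$ is a sum of $k$ integers in $[1.5u_i,1.8u_i]$. For each summand $d$, the set $B$ represents every element of $\fg\otimes\fp_i^d/\fp_i^{d+w_i}$, simultaneously for all $i$.

Let $X_1,\dots,X_N$ be a basis of $\fg$. Then $e^{k-1}\fg$ lies in the sum of the modules $\ad X_{j_1}\cdots\ad X_{j_{k-1}}(\fg)$. So products of $N^{k-1}$ iterated commutators, each of $k$ elements of $B$, cover the levels $[d_i+kv_i(e),d_i+w_i)$. For large $C$ these intervals have length at least $u_i/20$. Varying $d_i$, we cover the levels from $\lceil1.6(k+1)u_i\rceil$ to $\lceil1.6(k+2)u_i\rceil$ with boundedly many of them. Now multiply over $k=32,33,\dots,\lfloor K\rfloor$.
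\end{proof}

\begin{lemma}\label{roots}
For any ideal $\fb$ of $R\in\cR(D)$, every element of $G(\fb^2)$ is a product of $O(1)$ elements $u_\alpha(x)$ with $x\in\fb$.
\end{lemma}

\begin{proof}
It suffices to treat local rings, using a sequence of roots that depends only on $\bG$. If $\fb$ is proper, then $G(\fb^2)$ lies in the big cell, and its elements are bounded products of elements of the groups $u_\alpha(\fb^2)$ and $h_\alpha(1+\fb^2)$. If $\fb=R$, the Gauss decomposition $G=UU^-TU$ gives the same with $u_\alpha(R)$ and $h_\alpha(R^*)$. Every element of $\fb^2$ is a product $xy$ with $x,y\in\fb$. When $z=1+xy$ is a unit,
\[
h_\alpha(z)=u_\alpha(x)\,u_{-\alpha}(y)\,u_\alpha(-x/z)\,u_{-\alpha}(-yz).\qedhere
\]
\end{proof}

\begin{lemma}\label{dimension}
Let $R\in\cR(D)$. Every irreducible representation $\rho$ of $G$ is trivial on some $G(\fa)$ with $|R/\fa|\ll(\dim\rho)^{4N}$. If $R$ is local and $\rho$ is nontrivial, then $\dim\rho\geq(Q-1)/2$. In particular, for local $R$, proper subgroups of $G$ have index greater than $(Q-1)/2$.
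\end{lemma}

\begin{proof}
The representation $\rho$ is a tensor product of representations of the $G_i$. Fix a root $\alpha$. In each factor, choose a character of $u_\alpha(R_i)$ that occurs and has the smallest conductor ideal. Their product $\chi$ occurs in $\rho$, and if $\fc_\alpha$ is its conductor, then $\rho$ is trivial on $u_\alpha(\fc_\alpha)$.

The characters $x\mapsto\chi(y^2x)$ with $y\in R^*$ also occur. So $\dim\rho$ is at least the number of squares of units in $R/\fc_\alpha$, and \eqref{squares} gives $|R/\fc_\alpha|\ll(\dim\rho)^2$. By Lemma \ref{roots} we may take $\fa=(\bigcap_\alpha\fc_\alpha)^2$.

If $R$ is local and $\rho$ is nontrivial, some $\fc_\alpha$ is proper, which gives the second assertion. The last follows by applying it to a nontrivial constituent of $\ell^2(G/H)$.
\end{proof}

\end{document}
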